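\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ms}{\mathscr}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}

\begin{document}
\title{Anti-self-dual four-manifolds and the Hilbert sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Schoen and Yau, the universal cover of a compact conformally flat manifold of positive scalar curvature is a domain in the round sphere. We extend this uniformization to half conformally flat 4-manifolds. The universal cover embeds conformally in the unit sphere of a Hilbert space, in such a way that the Green function of its conformal Laplacian is the Newton kernel of the chordal distance. The embedding is unique up to M\"obius transformations. Using it, we bound the Weyl tensor and the signature sharply by the mass, and we identify the round circles on the embedded manifold in terms of fundamental divisors of the twistor space.
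\end{abstract}

\maketitle

\section{Introduction}
An oriented Riemannian 4-manifold is called anti-self-dual if the half $W^+$ of its Weyl tensor vanishes, and self-dual if this holds for the opposite orientation. These are the 4-manifolds which have a complex twistor space \cite{AHS}. A compact one is of positive type if its conformal class contains a metric of positive scalar curvature. The connected sums $n\CP_2$ carry many such structures \cite{Po,Le}, and quotients of some of their twistor spaces are among the Segre quartic surfaces studied by Honda \cite{Ho}. The explicit examples are understood through linear systems on the twistor spaces. But for $n\ge5$ there are twistor spaces over $n\CP_2$ without non-constant meromorphic functions \cite{DF}, so projective models cannot account for all manifolds of positive type.

When both halves of the Weyl tensor vanish, a model is always available. Schoen and Yau \cite{SY} showed that a compact conformally flat manifold of positive type is the quotient of a domain in the sphere by a Kleinian group. They proved this by identifying the Green function of the conformal Laplacian on the universal cover with the Newton kernel of the sphere.

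The purpose of this article is to show that one half of the Weyl tensor is enough, provided that the sphere may have infinite dimension. Our main result (Theorem \ref{thm:main}) implies that {\em the universal cover of any compact anti-self-dual manifold of positive type has a conformal embedding $\Phi$ into the unit sphere of a Hilbert space such that, for the induced metric, the Green function of the conformal Laplacian is}
$$
G(y,z)=\frac1{4\pi^2\,|\Phi(y)-\Phi(z)|^2}.
$$
The embedding is unique up to M\"obius transformations. It is the developing map in the conformally flat case, and the Veronese embedding in $S^7$ for the complex projective plane. No symmetry and no divisor on the twistor space is assumed. The theorem is proved for complete manifolds, so it also applies to simply connected ALE scalar-flat K\"ahler surfaces.

We then draw three consequences. First, the fundamental group becomes a Kleinian group of the Hilbert sphere with critical exponent less than one (Theorem \ref{thm:klein}). Second, the mass $m$ of the conformal Laplacian controls both the Weyl tensor and the whole Green function (Theorem \ref{thm:mass}). For compact $M$ with signature $\tau$, this gives
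$$
\int_M m^2\,dv\ \ge\ \frac{\pi^2}{72}\,|\tau|,
$$
with equality only for the standard $S^4$ and $\overline{\CP}_2$ (Theorem \ref{thm:vol}). The left side is the volume of the canonical metric of Habermann and Jost \cite{HJ,Ha}. Third, for compact simply connected $M$, four points are concyclic in the Hilbert sphere exactly when their twistor lines lie in one real fundamental divisor (Theorem \ref{thm:circle}).

The closest earlier work is that of Atiyah \cite{At}, who described $G$ by the Serre class of a twistor line. The additional property we need is a positivity of the kernel $1/G$. We deduce it from the fact that $G_E/G$ is a positive semi-definite kernel for every instanton $E$, where $G_E$ is the coupled Green function (Theorem \ref{thm:pos}). Over $S^4$ this fact can be read off from the ADHM construction \cite{ADHM} and the formula for $G_E$ in \cite{CFGT}. We prove it by an analogue of Schur's algorithm: a Schur complement of $G_E/G$ is a compression of the same kernel for another instanton. The new instanton comes from a variant of the 't~Hooft ansatz, modeled on the monads of \cite{ADHM}. Among closed hypersurfaces of Euclidean space, a Green function of the above form characterizes the round sphere \cite{CS}. Other geometric formulas and bounds for the mass are known for K\"ahler metrics \cite{HL} and Einstein metrics \cite{GM}.

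Section \ref{s:emb} contains the statement of the main theorem and preliminaries. The theorem is proved in Section \ref{s:pos}, and its consequences in Section \ref{s:geo}.

\section{Anti-self-dual manifolds and Newtonian embeddings}\label{s:emb}
We write $\Delta=d^*d$, and $L=\Delta+s/6$ for the conformal Laplacian.

\begin{definition}
A connected, complete, oriented Riemannian 4-manifold $(M,g)$ is {\em admissible} if $W^+=0$, $s\ge0$, $H^1(M;\RR)=0$, and $L$ has a positive Green function.
\end{definition}

The last condition is automatic unless $s\equiv0$. So the universal cover of a compact anti-self-dual manifold with $s>0$ is admissible. We denote the minimal positive Green function by $G$, and put
$$
G_x=G(x,\cdot),\qquad \sigma=\frac1{4\pi^2G},\qquad \sigma_x=\sigma(x,\cdot),
$$
with $\sigma=0$ on the diagonal. On $\RR^4$ we have $\sigma(y,z)=|y-z|^2$.

\begin{definition}
Let $\Phi$ be a smooth embedding of $M$ in the unit sphere of a real Hilbert space $\ms H$, with induced metric $\lambda^2g$. We call $\Phi$ {\em Newtonian} if
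\begin{equation}\label{newton}
|\Phi(y)-\Phi(z)|^2=\lambda(y)\lambda(z)\,\sigma(y,z)\qquad(y,z\in M),
\end{equation}
and {\em full} if its image lies in no proper closed subsphere.
\end{definition}

\begin{theorem}\label{thm:main}
Every admissible manifold has a full Newtonian embedding. Any two of them differ by a M\"obius isomorphism between the spheres.
\end{theorem}

For example, on $\overline{\CP}_2$ with the Fubini--Study metric of scalar curvature $24$, one has $\sigma=\sin^2({\rm dist})$. This is half the squared distance between the orthogonal projections onto two lines in $\CC^3$, so $\Phi$ is the Veronese embedding.

Until the end of Section \ref{s:pos}, $M$ is admissible. We first collect some standard facts about Green functions.

Let $\Sigma\subset M$ be a finite set. By an {\em instanton} on $M\setminus\Sigma$ we mean a Hermitian bundle $E$ of finite rank with an anti-self-dual unitary connection. Nothing is required near $\Sigma$ or at infinity. Let $G_E$ be the limit of the Dirichlet Green functions of $L_E=\nabla^*\nabla+s/6$ along an exhaustion of $M\setminus\Sigma$. For the trivial line bundle this is $G$, since points have zero capacity. Kato's inequality gives $|G_E|\le G$ in operator norm. For $\alpha\in C_c^\infty(E)$ we have, with $L^2$ inner products,
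\begin{equation}\label{var}
(G_E\alpha,\alpha)=\sup_{e\in C^\infty_c(E)}\big\{2\re(\alpha,e)-(L_Ee,e)\big\}.
\end{equation}
Moreover $G_E\alpha$ is the only solution of $L_Ev=\alpha$ with $|v|\le C\,G|\alpha|$ for some $C$. Indeed, the norm of the difference of two such solutions is a subsolution of $L$ bounded by a potential, and hence vanishes. We put
$$
P_E(y,z)=G_E(y,z)/G(y,z),\qquad P_E(y,y)={\rm id}.
$$
This kernel is conformally invariant.

Let $G^k$ be the Dirichlet Green functions of an exhaustion $\{\Omega_k\}$ of $M$, where $\Omega_k=M$ if $M$ is compact. Since $G-G^k\to0$, the maximum principle holds in the following form. If $K$ is a compact neighborhood of $x$ and $v\ge0$ is a subsolution of $L$ outside $K$, then
\begin{equation}\label{mp}
v=O(G_x)\ \text{ and }\ v\le cG_x\text{ on }\partial K
\quad\Longrightarrow\quad v\le cG_x .
\end{equation}
Green's formula gives $\int G_x^2\,|d(G^k_x/G_x)|^2=(G-G^k)(x,x)$. So the compactly supported functions $\chi_k=\min(1,2G^k_x/G_x)$, which eventually equal $1$ on any compact set, satisfy
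\begin{equation}\label{cut}
\int_M G_x^2\,|d\chi_k|^2\longrightarrow0 .
\end{equation}

For a chosen point $x$, we write
$$
\hat M=M\setminus\{x\},\qquad \hat g=\sigma_x^{-2}g,\qquad
\hat\sigma(y,z)=\frac{\sigma(y,z)}{\sigma_x(y)\sigma_x(z)} .
$$
The metric $\hat g$ is scalar-flat and has an asymptotically Euclidean end at $x$. Its Green function is $\hat G=1/(4\pi^2\hat\sigma)$.

Next we fix notation for spinors. The bundles $S^\pm$, and the auxiliary bundles $U$ below, need only exist locally, up to a common sign. The bundles $\End U$ and $\Hom(S^\pm,U)$ are then global. Clifford multiplication by an oriented orthonormal frame gives maps $q_i:S^+\to S^-$ with
$$
q_i^*q_j=\delta_{ij}+\varpi_{ij},\qquad q_iq_j^*+q_jq_i^*=2\delta_{ij},\qquad
\sum_i q_i^*Bq_i=2\tr B
$$
for $B\in\End S^-$. Here $\varpi$ is a self-dual 2-form with values in $\mathfrak{su}(S^+)$, and the $q_i/\sqrt2$ form an orthonormal basis of $\Hom(S^+,S^-)$. Repeated indices will be summed. The Dirac operator from $\Hom(S^+,U)$ to $\Hom(S^-,U)$ and its adjoint are
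$$
D\eta=(\nabla_i\eta)q_i^*,\qquad D^*\beta=-(\nabla_i\beta)q_i .
$$
For a scalar-flat anti-self-dual metric, $S^+$ is an instanton whose curvature is the trace-free Ricci tensor \cite{AHS}. In that case $D^*D=\nabla^*\nabla$ for every instanton $U$.

When $U=S^+$, we use the real form $\HH=\RR\oplus\mathfrak{su}(S^+)\simeq\RR\oplus\Lambda^+$ of $\End S^+$, and identify a 1-form $a$ with $a_iq_i^*$. Then $D(h+\phi)=dh+d^*\phi$, and $D^*a=0$ means $d^*a=d^+a=0$.

A section $\eta$ of $\Hom(S^+,U)$ satisfies the {\em twistor equation} if $\nabla_i\eta=-\beta q_i$ for some $\beta$. The equation is conformally invariant, with $|\eta|^2$ scaling as a length. Its symbol is injective, so bounded solutions extend smoothly over isolated points.

The absence of a logarithmic term in $G$ goes back to Atiyah \cite{At}. We include a local proof, since $M$ need not be compact.

\begin{proposition}\label{prop:smooth}
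The function $\sigma$ is smooth on $M\times M$.
\end{proposition}

\begin{proof}
Let $\rho$ be the distance. Near the diagonal we have Hadamard's expansion
\begin{equation}\label{had}
4\pi^2G=A_0\rho^{-2}+A_1\log\rho^2+A_2,
\end{equation}
with smooth $A_i$ and $A_0=1+O(\rho^2)$. Thus $\sigma_x=\rho^2+O(\rho^4\log\rho)$, and this may be differentiated. The trace-free Ricci tensor of $\hat g$ is $\Ric_0+2\sigma_x^{-1}(\nabla^2\sigma_x)_0$, whose $g$-norm is $O(\log\rho)$. So the instanton $V=(S^+,\hat\nabla)$ has finite action near $x$, and extends smoothly over $x$ by Uhlenbeck's theorem \cite{Uh}.

The identity $S^+\to V$ is parallel for $\hat g$. Hence $\eta=\sigma_x^{1/2}\,{\rm id}$ satisfies the twistor equation for $g$. It is bounded, so $|\eta|^2=2\sigma_x$ is smooth at $x$. By \eqref{had}, $\sigma_x\rho^2A_1(x,\cdot)\log\rho^2$ is then smooth, which forces $A_1(x,\cdot)$ to vanish to infinite order at $x$. As $x$ is arbitrary, $A_1\log\rho^2$ is smooth near the diagonal, and so is $\sigma$.
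\end{proof}

\section{Positivity of the Green functions}\label{s:pos}
\subsection{A vanishing theorem}
Fix $x\in M$ and a finite set $\Sigma\subset\hat M$. We work on $\hat M\setminus\Sigma$ with the metric $\hat g$. Let $\ms D$ denote the completion of the compactly supported sections of a bundle in the norm $\|\nabla\cdot\|_{L^2}$. It consists of $H^1_{\rm loc}$ sections, because a Green function exists. Put $r=1/\rho(x,\cdot)$ near $x$. For a function $h$,
\begin{equation}\label{inD}
h\in L^\infty,\quad dh\in L^2,\quad h/r\in L^2\text{ near }x
\quad\Longrightarrow\quad h\in\ms D .
\end{equation}
To see this, cut off on the annuli $R<r<2R$, on small balls about $\Sigma$, and by \eqref{cut} at infinity in $M$.

The next proposition is where completeness and $H^1(M;\RR)=0$ are used.

\begin{proposition}\label{prop:van}
The isometry $D:\ms D(\HH)\to L^2(\Lambda^1)$ is surjective.
\end{proposition}

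\begin{proof}
We first work on $(M,g)$, and show that for any compactly supported smooth 2-form $\mu$ there is a smooth self-dual form $\phi$ with
\begin{equation}\label{decay}
d^*\phi=d^*\mu,\qquad |\phi|\le CG_x^2 .
\end{equation}
On $\Lambda^+$ we have $2d^+d^*=\nabla^*\nabla+s/3$. Solve $d^+d^*\phi_k=d^+d^*\mu$ on $\Omega_k$ with zero boundary values. Since $s/3\ge s/6$, Kato's inequality gives $|\phi_k|\le 2G|d^+d^*\mu|\le CG_x$. So a subsequence converges to a smooth form $\phi$ with $|\phi|\le CG_x$.

The form $d^*\phi_k$ is the orthogonal projection of $d^*\mu$ to $d^*H^1_0(\Omega_k;\Lambda^+)$. Hence $d^*\phi$ is its projection to the closure of $d^*C_c^\infty(\Lambda^+)$. The difference $c=d^*\mu-d^*\phi$ is in $L^2$ and satisfies $d^+c=0$. For a cut-off function $\chi$, Stokes' theorem gives
$$
\int\chi^2|dc|^2=-\int\chi^2\,dc\wedge dc\le2\,\|\chi\,dc\|\,\|d\chi\wedge c\|.
$$
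By completeness $dc=0$. Then $c$ is orthogonal to both $d^*\mu$ and $d^*\phi$, so $c=0$.

We now improve the decay, by the refined Kato inequality in its conformal form (cf.\ \cite{Se}). Outside a compact neighborhood $K$ of $\{x\}\cup{\rm supp}\,\mu$ the form $\phi$ is closed. Where it is non-zero, it has constant length for the metric $|\phi|g$. The Weitzenb\"ock formula shows that this metric has non-positive scalar curvature, that is, $L|\phi|^{1/2}\le0$. For $\epsilon>0$, the function $v=(|\phi|^{1/2}-\epsilon)_+$ is therefore a subsolution outside $K$, as $s\ge0$. It satisfies $v\le|\phi|/4\epsilon=O(G_x)$. By \eqref{mp} we get $v\le c_0G_x$ with $c_0$ independent of $\epsilon$. This proves \eqref{decay}.

Now let $a$ be an $L^2$ form on $(\hat M\setminus\Sigma,\hat g)$ with $D^*a=0$. We must show $a=0$. In terms of $g$ we have $\int G_x^2|a|^2<\infty$. So $a\in L^2_{\rm loc}(M)$, and $d^+a=0$ holds weakly on all of $M$. Thus $(a,d^*(\chi_k\phi))=0$, and for large $k$
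$$
|(a,d^*\mu)|=|(a,\chi_kd^*\phi)|\le C\int|a|\,|d\chi_k|\,G_x^2
\le C\,\|G_xa\|\,\|G_xd\chi_k\| .
$$
By \eqref{cut} we get $da=0$. Hence $a=dh$ on $\hat M\setminus\Sigma$.

Return to the metric $\hat g$. By Hardy's inequality on the Euclidean end, we may add a constant to $h$ so that $h/r\in L^2$ there. The truncations $h_T$ of $h$ at the levels $\pm T$ lie in $\ms D$ by \eqref{inD}. As $a$ is coclosed, $\|dh_T\|^2=(a,dh_T)=0$. So $a=0$.
\end{proof}

\subsection{Enlargement of an instanton}
The following construction is local. Let $E$ and $U$ be instantons on a scalar-flat anti-self-dual manifold, and let $\psi:\Hom(S^-,U)\to E$ be a bundle map which satisfies the Dirac equation
\begin{equation}\label{dirac}
\big((\nabla_i\psi^*)e\big)q_i=0\qquad(e\in E).
\end{equation}
Equivalently, $(\nabla_i\psi)(\eta q_i^*)=0$ for all $\eta\in\Hom(S^+,U)$. Write $\psi^*\psi(\beta)=\sum_aR_a\beta B_a$ with $R_a\in\End U$ and $B_a\in\End S^-$, and put $N=\sum_a(\tr B_a)R_a$. Then
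\begin{equation}\label{N}
\sum_i|\psi(\eta q_i^*)|^2=2\ip{\eta}{N\eta}.
\end{equation}
Suppose that $f$ is a positive definite Hermitian endomorphism of $U$ with
\begin{equation}\label{f}
\nabla^*\nabla f=4N .
\end{equation}
We give $\tilde E=E\oplus\Hom(S^+,U)$ the metric $|e|^2+\ip{\eta}{f\eta}$ and the connection
\begin{equation}\label{conn}
\begin{split}
\tilde\nabla_i(e,\eta)&=\big(\nabla_ie-\psi(\eta q_i^*),\ \nabla_i\eta+\beta q_i\big),\\
\beta=\beta(e,\eta)&=f^{-1}\big(\tfrac12(\nabla_jf)\eta q_j^*+\psi^*e\big).
\end{split}
\end{equation}
When $E=0$ and $f$ is a scalar, this is the 't~Hooft ansatz.

\begin{lemma}\label{lem:enl}
The bundle $\tilde E$ is an instanton. For compactly supported sections,
\begin{equation}\label{form}
\int|\tilde\nabla(e,\eta)|^2=\int|\nabla e|^2+\int\big|f^{-1/2}\big(D(f\eta)+2\psi^*e\big)\big|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The two terms in \eqref{conn} which involve $\psi$ are negative adjoints of each other. Also $\re\ip{\eta}{(\nabla_jf)\eta q_j^*q_i}=\ip{\eta}{(\nabla_if)\eta}$, since $\varpi_{ji}$ is skew-Hermitian. So $\tilde\nabla$ is unitary.

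For a complex tangent vector $v$, put $q_v=v_iq_i$ and $\bar q_v=v_iq_i^*$. The second map is the adjugate of the first. It suffices to show that the curvature vanishes on pairs $v,v'$ for which $q_v$ and $q_{v'}$ kill a common non-zero spinor, since the bivectors $v\wedge v'$ span $\Lambda^+\otimes\CC$. For such a pair $q_v\bar q_{v'}=q_{v'}\bar q_v=0$. With $\theta=\bar q_vq_{v'}$, the Clifford relations give
$$
q_{v'}q_j^*q_v=2v_jq_{v'},\quad
v_jq_{v'}-v'_jq_v=\tfrac12q_j\theta,\quad
v_j\bar q_{v'}-v'_j\bar q_v=-\tfrac12\theta q_j^* .
$$
Writing $q_v$ and $q_{v'}$ as matrices of rank at most one, we also get
$$
\bar q_vBq_{v'}-\bar q_{v'}Bq_v=(\tr B)\,\theta\qquad(B\in\End S^-).
$$

Write $\tilde\nabla=\nabla+A$. As $\nabla$ is anti-self-dual, the curvature on $(v,v')$ is $(\nabla_vA)_{v'}+A_vA_{v'}$ minus the same expression with $v$ and $v'$ exchanged. Apply it to $(e,\eta)$. The first component is $\frac12(\nabla_j\psi)(\eta\theta q_j^*)$, which is zero by \eqref{dirac}. In the second component of $((\nabla_vA)_{v'}+A_vA_{v'})(e,\eta)$, the two terms $\mp f^{-1}(\nabla_vf)\beta q_{v'}$ cancel, and there remains
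$$
f^{-1}\Big\{\big(\tfrac12(\nabla_v\nabla_jf)\eta q_j^*+(\nabla_v\psi^*)e\big)q_{v'}
-\psi^*\psi(\eta\bar q_{v'})\,q_v\Big\}.
$$
Subtracting the exchanged expression gives
$$
f^{-1}\Big\{\tfrac14(\nabla_k\nabla_jf)\eta q_j^*q_k+\tfrac12\big((\nabla_k\psi^*)e\big)q_k+N\eta\Big\}\theta .
$$
The first term in braces is $-\frac14(\nabla^*\nabla f)\eta$, because $\End U$ is an instanton. So the whole expression vanishes by \eqref{dirac} and \eqref{f}.

For \eqref{form}, write $|\cdot|_f$ for norms weighted by $f$. The last integrand in \eqref{form} is $|D\eta+2\beta|_f^2$. So the left integrand minus the two right ones is
\begin{multline*}
|\nabla\eta|_f^2-|D\eta|_f^2-\re\ip{D\eta}{(\nabla_if)\eta q_i^*}+2\ip{\eta}{N\eta}\\
-2\re\ip{D\eta}{\psi^*e}-2\re\ip{\nabla_ie}{\psi(\eta q_i^*)} .
\end{multline*}
The second line integrates to zero by \eqref{dirac}. Since $\Hom(S^+,U)$ is an instanton, integration by parts gives
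$$
\int|\nabla\eta|_f^2-|D\eta|_f^2=\re\int\ip{\eta}{(\nabla_if)(\nabla_j\eta)\varpi_{ji}} .
$$
So the first three terms integrate to
$$
-\re\int\ip{\eta}{(\nabla_if)\nabla_i\eta}=-\frac12\int\ip{\eta}{(\nabla^*\nabla f)\eta},
$$
and this cancels the fourth by \eqref{f}.
\end{proof}

Proposition \ref{prop:van} lets us compute parts of the Green function of $\tilde E$.

\begin{lemma}\label{lem:green}
Suppose that the above data are given on $(\hat M\setminus\Sigma,\hat g)$, and that $U$ is a parallel subbundle of $\CC^l\otimes S^+$.
\begin{enumerate}
\item[(i)] The compression of $\hat G_{\tilde E}$ to the summand $E$ is $\hat G_E$.
\item[(ii)] Let $E=0$, $U=S^+$, $\Sigma=\{b\}$ and $f=w:=\hat G(b,\cdot)$. Then the identity section $1$ of $\tilde E=\End S^+$ satisfies
\begin{equation}\label{gram}
\ip{1}{P_{\tilde E}(y,z)1}
=4\pi^2w(y)w(z)\big\{\hat\sigma(y,b)+\hat\sigma(z,b)-\hat\sigma(y,z)\big\}.
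\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For $\epsilon>0$, the endomorphism $f_\epsilon=f+\epsilon$ also satisfies \eqref{f}, and defines an instanton $\tilde E_\epsilon$. For compactly supported $\alpha$, the sections $\hat G_{\tilde E_\epsilon}\alpha$ are bounded by $C\,\hat G|\alpha|$ as $\epsilon\to0$. By elliptic estimates and the uniqueness stated after \eqref{var}, they converge to $\hat G_{\tilde E}\alpha$. So we may compute with $f_\epsilon$.

By Proposition \ref{prop:van}, the sections $D\Psi$ with $\Psi\in C_c^\infty(\Hom(S^+,U))$ are dense in $L^2$. As $f_\epsilon^{-1}$ is bounded, they are also dense in the $L^2$ space with weight $f_\epsilon^{-1}$. Put $\Psi=f_\epsilon\eta$ in \eqref{form}. For fixed $e$, the infimum over $\Psi$ of the last integral is zero. Now (i) follows from \eqref{var}.

For (ii), let $\alpha$ be a real test function and $v=\hat G\alpha$. The $L^2$ product of $\alpha1$ with $\eta$ in $\tilde E_\epsilon$ is $\int\alpha\tr\Psi=(D(v1),D\Psi)$. By \eqref{var}, \eqref{form} and density,
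$$
(\hat G_{\tilde E_\epsilon}\alpha1,\alpha1)=\int f_\epsilon|D(v1)|^2=2\int(w+\epsilon)|dv|^2 .
$$
Since $2|dv|^2=2v\alpha-\Delta(v^2)$, we have
$$
2\int w|dv|^2=2\int wv\alpha-v(b)^2 .
$$
Indeed, this is exact for the Dirichlet problems on an exhaustion of $\hat M$, and it passes to the limit because $w$ is bounded away from $b$ and integrable near $b$. The connection \eqref{conn} preserves $\HH$, so the kernel $\ip{1}{\hat G_{\tilde E}(y,z)1}$ is real and symmetric. It therefore equals $(w(y)+w(z))\hat G(y,z)-w(y)w(z)$. Dividing by $\hat G$ gives \eqref{gram}. The formula also holds for $y=z$, where both sides are $2w(y)$.
\end{proof}

\subsection{Schur's algorithm for instantons}
\begin{theorem}\label{thm:pos}
Let $E$ be an instanton on $M\setminus\Sigma$. For any distinct points $y_1,\dots,y_n$ of $M\setminus\Sigma$, the block matrix $\big(P_E(y_i,y_j)\big)$ is positive semi-definite.
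\end{theorem}

\begin{proof}
We use induction on $n$, for all $E$ and $\Sigma$ simultaneously. The case $n=1$ is trivial. Put $x=y_n$ and $u=P_E(\cdot,x)$. It suffices to find an instanton $E'$ on $\hat M\setminus\Sigma$ and a bundle map $\iota:E\to E'$ such that
\begin{equation}\label{schur}
P_E(y,z)-u(y)u(z)^*=\iota(y)^*P_{E'}(y,z)\,\iota(z),
\end{equation}
because the left side is the Schur complement of the last diagonal block. We work with the metric $\hat g$.

The section $u$ of $\Hom(E_x,E)$ is harmonic and $|u|\le1$. In a radial trivialization at $x$, Hadamard's expansion gives $u=1+O(\rho^2\log\rho)$ and $|\nabla u|_g=O(\rho\log\rho)$. So $\nabla u$ is in $L^2$ near $x$. It is in $L^2$ elsewhere by the inequality $\|\chi\nabla u\|\le2\|u\,d\chi\|$ and the cut-offs used for \eqref{inD}. By \eqref{inD}, the entries of $1-u^*u$ lie in $\ms D$.

Take $U=E_x\otimes S^+$ and define $\psi$ by $\psi^*e=\frac12(\nabla_ju)^*e\otimes q_j^*$, so that
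$$
\psi(\xi\otimes q_i^*)=(\nabla_iu)\xi\qquad(\xi\in E_x).
$$
Equation \eqref{dirac} holds because $u$ is harmonic and $E$ is an instanton. Put $T=\nabla_ju\otimes q_j:U\to E\otimes S^-$. Then $\psi(\eta q_i^*)=\frac12\tr(T\eta q_i^*)$, where the trace is over $S^-$. Hence $4N=T^*T$ by \eqref{N}.

We next construct $f$. The $\End E_x$-valued 1-form $(\nabla u)^*u$ is in $L^2$. Its Hermitian part is $\frac12d(u^*u)$. Its skew-Hermitian part is coclosed, so by Proposition \ref{prop:van} it equals $-D\phi$ for a smooth section $\phi\in\ms D$ of $\mathfrak u(E_x)\otimes\mathfrak{su}(S^+)$. Then
$$
f=\tfrac12(1-u^*u)\otimes1+\phi
$$
is a Hermitian endomorphism of $U$. It belongs to $\ms D$ and satisfies
\begin{equation}\label{Df}
(\nabla_jf)q_j^*=-(\nabla_ju)^*u\otimes q_j^* .
\end{equation}
Applying $D^*$ we get $\nabla^*\nabla f=T^*T=4N$.

Solve the last equation with zero boundary values on an exhaustion. The solutions are positive semi-definite by the maximum principle. They are orthogonal projections of $f$ in $\ms D$, so they converge to $f$. Thus $f\ge0$.

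If $f$ has a kernel, we remove it as follows. For each $j$, the sum of the $j$ lowest eigenvalues of $f$ is non-negative and superharmonic. So $f$ has constant rank. For a local section $\zeta$ of $\ker f$, expanding $\ip{\nabla^*\nabla(f\zeta)}{\zeta}=0$ gives
$$
|T\zeta|^2+2\ip{f\nabla_i\zeta}{\nabla_i\zeta}=0 .
$$
Hence $\ker f$ is parallel and is killed by $T$. We may therefore replace $U$ by $(\ker f)^\perp$, on which $f>0$. Let $p$ be the projection to this subbundle, and form the instanton $\tilde E$ of Lemma \ref{lem:enl}.

For $\xi\in E_x$, consider the section $s_\xi=(u\xi,\,p(\xi\otimes1))$ of $\tilde E$. By \eqref{Df} we have $\beta(s_\xi)=0$, so \eqref{conn} shows that $s_\xi$ is parallel. Also
$$
|s_\xi|^2=|u\xi|^2+\ip{\xi}{(1-u^*u)\xi}=|\xi|^2 .
$$
So $\tilde E$ is the orthogonal sum of the trivial instanton with fiber $E_x$ and an instanton $E'$. The inclusion $E\to\tilde E$ has first component $u^*$, and we call its second component $\iota$. Then Lemma \ref{lem:green}(i), divided by $\hat G$, is \eqref{schur}.
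\end{proof}

\subsection{Construction of the embedding}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose distinct points $x,b\in M$. Apply Theorem \ref{thm:pos} to the instanton of Lemma \ref{lem:green}(ii), which is defined on $M\setminus\{x,b\}$. By \eqref{gram}, the kernel
$$
\tfrac12\{\hat\sigma(y,b)+\hat\sigma(z,b)-\hat\sigma(y,z)\}
$$
is positive semi-definite on $\hat M$. As in \cite{Sch}, it is the Gram kernel of a map $Y$ from $\hat M$ to a real Hilbert space, and
\begin{equation}\label{Y}
Y(b)=0,\qquad |Y(y)-Y(z)|^2=\hat\sigma(y,z).
\end{equation}
Let $\Phi$ be the composition of $Y$ with the inverse stereographic projection, and send $x$ to the pole. Then \eqref{newton} holds on $M\times M$ with
$$
\lambda=\frac2{\sigma_x(1+|Y|^2)}=\frac2{\sigma_x+\sigma_b/\sigma(x,b)} ,
$$
which is a smooth positive function on $M$.

By Proposition \ref{prop:smooth} the kernel $\ip{\Phi(y)}{\Phi(z)}$ is smooth, and hence so is $\Phi$. Since $\sigma/\rho^2\to1$ on the diagonal, $\Phi$ is an immersion which induces $\lambda^2g$. Suppose $\Phi(z_k)\to\Phi(y)$, and take $y'\ne y$. Then $G_y(z_k)/G_{y'}(z_k)\to\infty$ by \eqref{newton}. By the maximum principle this ratio is bounded outside any neighborhood of $y$, so $z_k\to y$. Thus $\Phi$ is an embedding. It becomes full if we pass to the smallest closed subsphere containing its image.

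For uniqueness, give $\ms H\oplus\RR$ the Lorentzian form $|v|^2-t^2$. A Newtonian embedding lifts to the map $X=(\Phi,1)/\lambda$ into the light cone, and
\begin{equation}\label{X}
\ip{X(y)}{X(z)}=-\tfrac12\sigma(y,z).
\end{equation}
If $\Phi$ is full, the vectors $X(y)$ span a dense subspace. The vector
\begin{equation}\label{o}
o=\big(X(x)+X(b)\big)/\sqrt{\sigma(x,b)}
\end{equation}
has square $-1$. So $\ip vv+2\ip vo^2$ is the square of an equivalent Hilbert norm, and on the span it is determined by $\sigma$. Hence the correspondence between two such lifts extends to a Lorentzian isometry preserving the future cone. This is a M\"obius isomorphism of the spheres (cf.\ \cite{MP}).
\end{proof}

\section{Geometry of the embedded manifolds}\label{s:geo}
\subsection{Kleinian uniformization}
M\"obius transformations act isometrically on the hyperbolic space of future unit vectors in $\ms H\oplus\RR$. We write $d$ for its distance. The critical exponent of a group $\Gamma$ is the infimum of the numbers $t\ge0$ for which $\sum_{\gamma\in\Gamma}e^{-t\,d(o,\gamma o)}$ converges. The limit set consists of the accumulation points of $\Gamma o$ on the sphere.

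\begin{theorem}\label{thm:klein}
Let $M$ be a compact anti-self-dual manifold of positive type, $\Gamma=\pi_1(M)$, and $\Phi$ the full Newtonian embedding of the universal cover $\tilde M$. Then $\Gamma$ acts faithfully by M\"obius transformations, and $M$ is conformal to $\Phi(\tilde M)/\Gamma$. The orbit map of $\Gamma$ into the hyperbolic space is a quasi-isometric embedding, and the critical exponent is less than one. The closure of $\Phi(\tilde M)$ is the disjoint union of $\Phi(\tilde M)$ and the limit set.
\end{theorem}

\begin{proof}
Choose a metric with $s>0$ on $M$. The uniqueness argument above gives an action with $\gamma X(y)=X(\gamma y)$. It is faithful since $\Phi$ is injective. By \eqref{X}, \eqref{o} and Harnack's inequality, for all but finitely many $\gamma$ we have
$$
\cosh d(o,\gamma o)\asymp\sigma(x,\gamma x)\le Ce^{C|\gamma|},
$$
where $|\gamma|$ is the word length and $\asymp$ means that the ratio is bounded above and below.

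Let $\ell$ be a smooth function on $\tilde M$, at bounded distance from $\rho(x,\cdot)$, with bounded gradient and Laplacian. For small $\epsilon>0$ we have $Le^{\epsilon\ell}\ge c\,e^{\epsilon\ell}$ with $c>0$. So $\int G_xe^{\epsilon\ell}<\infty$ by the maximum principle, and Harnack's inequality gives
$$
\sum_\gamma e^{\epsilon|\gamma|-d(o,\gamma o)}<\infty .
$$
Together with $d(o,\gamma o)\le C|\gamma|+C$, this proves the assertions on the orbit map and the exponent.

Finally, apply a M\"obius transformation so that $o=(0,1)$, and write $\gamma o=\cosh d(o,\gamma o)\,(p_\gamma,1)$. Let $y$ range over a compact fundamental domain. Then $1/\lambda(\gamma y)=-\ip{X(\gamma y)}{o}\asymp\cosh d(o,\gamma o)$, while $\ip{X(\gamma y)}{\gamma o}=\ip{X(y)}{o}$ is bounded. Therefore $1-\ip{\Phi(\gamma y)}{p_\gamma}\to0$, and $|\Phi(\gamma y)-p_\gamma|\to0$ as $\gamma\to\infty$. So the limits of $\Phi$ along divergent sequences are exactly the limit points of $\Gamma$. None of them lies in $\Phi(\tilde M)$, because $\Phi$ is an embedding.
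\end{proof}

\subsection{The mass and the Weyl tensor}
Given $x$, choose a metric in the conformal class with $\Ric(x)=0$. Then
$$
4\pi^2G_x=\rho^{-2}+m(x)+O(\rho).
$$
The constant $m(x)$ is the {\em mass}. It is a fixed positive multiple of the ADM mass of $\hat g$, and the tensor $mg$ depends only on the conformal class \cite{LP,Ha}. We regard the Weyl tensor $W$ as an endomorphism of $\Lambda^-$, with the curvature operator of the unit sphere normalized to be the identity.

\begin{theorem}\label{thm:mass}
Let $M$ be admissible and $x\in M$.
\begin{enumerate}
\item[(i)] Every eigenvalue of $W(x)$ is at least $-12m(x)$. In particular $m(x)\ge0$ and $|W(x)|^2\le864\,m(x)^2$.
\item[(ii)] Define the harmonic map $u:\hat M\to T_x^*M\simeq\RR^4$ by $u(y)=\frac12d_x\log G(x,y)$. Then for all $y,z\in\hat M$,
$$
|u(y)-u(z)|^2\le\frac1{4\pi^2\hat G(y,z)}\le|u(y)-u(z)|^2+6m(x).
$$
\end{enumerate}
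\end{theorem}

\begin{proof}
The statements are conformally invariant, so assume $\Ric(x)=0$. Write $X_i$ and $X_{ij}$ for the covariant derivatives of the lift $X$ at $x$. By \eqref{X},
$$
\ip{X}{X}=\ip{X}{X_i}=\ip{X_{ij}}{X_k}=0,\qquad
\ip{X_i}{X_j}=-\ip{X_{ij}}{X}=\delta_{ij}.
$$
Put $Q_{ij,kl}=\ip{X_{ij}}{X_{kl}}$. Along a geodesic from $x$ with unit tangent $v$, we obtain $\sigma_x=t^2-\frac1{12}Q(v,v,v,v)\,t^4+O(t^5)$. So $Q(v,v,v,v)=12m$. Polarizing this, and using the Gauss equation $R_{ijkl}=Q_{ik,jl}-Q_{il,jk}$, we get
\begin{equation}\label{Q}
3Q_{ij,kl}=12m(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})+W_{ikjl}+W_{iljk}.
\end{equation}
The trace-free symmetric tensors form the space $\Lambda^+\otimes\Lambda^-$, on which \eqref{Q} reads
\begin{equation}\label{Q0}
Q=\tfrac23\cdot1\otimes(12m+W).
\end{equation}
For example, $h={\rm diag}(1,1,-1,-1)$ gives $3Q(h,h)=96m+16W_{1212}$. For trace-free $h$, the vector $h_{ij}X_{ij}$ lies in $X^\perp$, where the Lorentzian form is semi-definite. This proves the first assertion of (i). The rest follows since $W$ is trace-free, so that $|W|^2$ is at most $6$ times the square of its lowest eigenvalue.

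For (ii), put $Z(y)=X(y)/\sigma_x(y)$ and $c=X_{ii}/8$. Both have inner product $-\frac12$ with $X(x)$, and $\ip{X_i}{Z}=u_i$. The equation $L(1/\sigma_y)=0$ at the point $x$ says that $\ip cZ=-\frac12|u|^2$. By \eqref{Q}, $\ip cc=\frac32m$. So $Z-c$ lies in $X(x)^\perp$ and has square $|u|^2+\frac32m$. Hence
$$
Z-c=u_iX_i+\nu,\qquad \nu\perp X(x),X_1,\dots,X_4,\qquad \ip\nu\nu=\tfrac32m .
$$
Now $\hat\sigma(y,z)$ is the square of $Z(y)-Z(z)$. It therefore equals $|u(y)-u(z)|^2$ plus the square of $\nu(y)-\nu(z)$, and the last term lies between $0$ and $6m$.
\end{proof}

Thus $Y$ embeds $(\hat M,\hat g)$ isometrically in the product of $\RR^4$ and a sphere of radius $\sqrt{3m(x)/2}$. If $m$ vanishes at one point, then $\Phi(M)$ lies in a round $S^4$. This recovers the four-dimensional case of the theorem of Schoen and Yau. Indeed, if $M$ is simply connected and conformally flat, the pull-back of the Green function of $S^4$ by the developing map dominates $G$, so $m\le0$.

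On $\overline{\CP}_2$ with $s=24$ we have $m=1/6$, the eigenvalues of $W$ are $4,-2,-2$, and the volume is $\pi^2/2$. So the constants in (i) and in the next theorem are sharp.

\begin{theorem}\label{thm:vol}
A compact anti-self-dual manifold $M$ of positive type satisfies
$$
\int_Mm^2\,dv\ge\frac{\pi^2}{72}|\tau(M)|.
$$
Equality holds only for the standard conformal structures on $S^4$ and $\overline{\CP}_2$.
\end{theorem}

\begin{proof}
The Green function of $M$ is the sum of the translates of that of $\tilde M$. So the mass of $M$ is at least that of $\tilde M$, and strictly larger unless $\pi_1(M)=1$. The inequality now follows from Theorem \ref{thm:mass}(i) and $\int|W|^2=12\pi^2|\tau|$.

Suppose that equality holds. Then $M$ is simply connected, and $W$ has eigenvalues $24m,-12m,-12m$ everywhere. If $m$ has a zero, then $M=S^4$ as above. Otherwise the simple eigenvalue defines an almost complex structure $J$, compatible with the opposite orientation. We show that $J$ is integrable.

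Let $B$ be the Hessian of $X$ modulo the span of $X$ and $dX$. By \eqref{Q0}, $B$ vanishes on $S^2T^{1,0}$ and is injective on trace-free tensors of type $(1,1)$. Moreover the Hessian itself takes values in $\CC X$ on $S^2T^{1,0}$. These properties are conformally invariant. Take a local unitary frame $v_1,v_2$ of $T^{1,0}$. The $(0,1)$-parts of $\nabla_{v_a}v_1$ and $\nabla_{v_a}v_2$ have the form $t_a\bar v_2$ and $-t_a\bar v_1$. The identity $(v_1v_2-v_2v_1)v_1X=[v_1,v_2]v_1X$, taken modulo $X$ and $dX$, becomes
$$
2t_2\,B(v_1,\bar v_2)+t_1\big(B(v_1,\bar v_1)-B(v_2,\bar v_2)\big)=0 .
$$
So $t_1=t_2=0$, and $J$ is integrable.

The Weitzenb\"ock formula gives $b_2^+(M)=0$. So this complex surface has a positive definite intersection form, of rank $n=|\tau|\ge1$. Then $c_1^2=4+5n$ and $c_2=2+n$. Simply connected compact complex surfaces satisfy $c_1^2\le3c_2$ \cite{BHPV}, so $n=1$. By Poon \cite{Po}, a simply connected self-dual manifold of positive type and signature one is conformal to the Fubini--Study $\CP_2$.
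\end{proof}

\subsection{Round circles and fundamental divisors}
Let $F$ be the natural square root of the anti-canonical bundle of the twistor space. Members of $|F|$ are called fundamental divisors. By the Penrose transform \cite{Hi,Pon}, real sections of $F$ correspond to {\em twistor forms}. These are the sections $\omega$ of $\mathfrak{su}(S^+)$ for which $\nabla_i\omega$ is the trace-free part of $-\beta q_i$ for some real 1-form $\beta$. The divisor contains the twistor line over $y$ exactly when $\omega(y)=0$. The equation is conformally invariant, with $|\omega|$ scaling as a length, and its symbol is injective. At a point where $\beta\ne0$, the map $\nabla\omega$ is onto, and its kernel is spanned by the vector dual to $\beta$.

\begin{theorem}\label{thm:circle}
Let $M$ be compact, simply connected, anti-self-dual and of positive type. Four distinct points of $M$ are mapped by $\Phi$ into a round circle if and only if their twistor lines lie in one real fundamental divisor. In that case the whole circle lies in $\Phi(M)$, and it parameterizes the twistor lines in the divisor.
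\end{theorem}

\begin{proof}
Call the points $x,b,y,z$. We use the metric $\hat g$, the map $Y$ of \eqref{Y}, and the quaternion norm on $\HH$. Note that $Y$ is a proper isometric embedding.

Suppose that $Y(b),Y(y),Y(z)$ lie on a line $l$. Let $\tilde E$ be as in Lemma \ref{lem:green}(ii), and let $e=1/\sqrt{2w}$ be its unit scalar section. By \eqref{gram}, $\ip{e(y')}{P_{\tilde E}(y',z)e(z)}$ is the cosine of the angle between $Y(y')$ and $Y(z)$. The section $\eta=P_{\tilde E}(\cdot,z)e(z)$ is harmonic for the metric $\sigma_z^{-2}g$. Its length in $\tilde E$ is at most $1$, and equals $1$ at $y$. By the strong maximum principle it is parallel.

Write $\eta=h+\omega\in\HH$. By \eqref{conn}, $\omega$ is a twistor form. The quaternion norm of $\eta$ is a constant multiple of $|Y|$, and $h/|\eta|$ is the above cosine. So $|\omega|$ is a non-zero constant multiple of the distance from $Y$ to $l$. Measured in $g$, the form $\omega$ tends to zero at $x$, $b$ and $z$, and hence extends to $M$. The distance to $l$ cannot vanish to second order on an immersed 4-manifold. So $\beta\ne0$ at every zero of $\omega$ in $\hat M$, and these zeros form a 1-manifold. Its image is open and closed in $l$, and is therefore all of $l$.

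Conversely, let $\omega\not\equiv0$ be a twistor form which vanishes at the four points, and let $C\subset M$ be its zero set. For $\hat g$ we have $D\omega=-3\beta$, so $\nabla^*\nabla\omega=-3D^*\beta$. The defining equation also gives $\nabla^*\nabla\omega=-D^*\beta$, as $\beta$ is coclosed. Hence $D^*\beta=0$. Since $\omega(x)=0$, we have $|\beta|_g=O(\rho^{-2})$. So $d^+\beta=0$ holds on all of $M$ in the sense of currents, and Hodge theory gives $\beta=-dh$.

For $p\in C\setminus\{x\}$, the section $\eta_p=h-h(p)+\omega$ is harmonic and satisfies $\nabla_i\eta_p=-\beta q_i$. So $n_p=|\eta_p|^2$ satisfies
$$
|dn_p|^2=4|\beta|^2n_p,\qquad \Delta n_p=-8|\beta|^2 .
$$
Thus $1/n_p$ is harmonic where it is finite. It is therefore superharmonic and locally integrable, which forces $\beta(p)\ne0$. Exchanging the roles of $x$ and $p$, we see that the zero at $x$ is also transverse. So $C$ is a compact 1-manifold, and $h$ is strictly monotone along each component of $C\setminus\{x\}$. It follows that $C$ is connected, and that $p$ is the only zero of $n_p$.

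By B\^ocher's theorem, $G_x/n_p$ is a linear combination of $G_p$ and $G_x$. The coefficient of $G_x$ vanishes, because $n_p$ is unbounded near $x$. So $n_p=\kappa_p\hat\sigma(p,\cdot)$ for some $\kappa_p>0$, and
$$
(h(p)-h(p'))^2=\kappa_p\,|Y(p)-Y(p')|^2\qquad(p,p'\in C\setminus\{x\}).
$$
By symmetry $\kappa_p$ does not depend on $p$. So $Y(C\setminus\{x\})$ lies on a line, and $\Phi(C)$ is a round circle.
\end{proof}

\section{Concluding remarks}
By uniqueness and averaging, every compact group of conformal transformations of an admissible manifold acts on the Hilbert sphere by rotations, after a M\"obius transformation. This applies to the circle actions which give rise to minitwistor spaces. We have not addressed the question in \cite{Ho} of which Segre surfaces occur as such quotients. It would be interesting to read off the quotient from the rotation and from the round circles of Theorem \ref{thm:circle}.

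Two further questions are left open here. We do not know whether a compact 4-manifold with a Newtonian embedding has to be half conformally flat. Nor does Theorem \ref{thm:main} decide whether a simply connected self-dual manifold of positive type is diffeomorphic to $n\CP_2$. It does turn this into a question about submanifolds of the Hilbert sphere whose second fundamental form is prescribed by \eqref{Q}.

\end{document}
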